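\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}

\title[Fixed points for $\Aut(F_n)$ on uniformly convex spaces]{Fixed points for automorphism groups of free groups\\ on uniformly convex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

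\begin{abstract}
We prove that every affine isometric action of $\Aut(F_n)$ on a uniformly convex Banach space has a fixed point, provided that $n$ is large in terms of the modulus of convexity. The result extends to subgroups of finite index and to uniformly Lipschitz actions. To our knowledge it is new already for $L^p$ with a fixed large $p$. The proof uses the root system grading the Nielsen transvections to decompose a displacement function, in place of the square of the Laplace operator.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Delorme and Guichardet, a countable group has Kazhdan's property $T$ precisely when all of its affine isometric actions on Hilbert spaces have fixed points. Bader--Furman--Gelander--Monod \cite{BFGM} began the systematic study of the same condition for other Banach spaces $X$, and named it \emph{property $F_X$}. The natural setting is that of uniformly convex spaces, since every countable group acts properly on some space that is merely reflexive and strictly convex \cite{BG}.

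Property $T$ implies $F_{L^p}$ for $1\leqslant p<2+\eps$, with $\eps>0$ depending on the group; the part above $2$ is due to Fisher and Margulis, see \cite{BFGM}. Beyond this range Kazhdan groups behave in very different ways. Every infinite hyperbolic group fails $F_{L^p}$ for large $p$, by Bourdon--Pajot \cite{BP} and Yu \cite{Yu}. Lattices in simple groups of higher rank have $F_X$ for every uniformly convex $X$. This was conjectured in \cite{BFGM}, and proved through the work of Lafforgue \cite{Laf}, Oppenheim \cite{Opp}, and de Laat--de la Salle \cite{LS}, among others.

The group $\Aut(F_n)$ has features of both kinds: it maps onto $\GL_n(\Z)$, and it has rich actions on hyperbolic spaces. It has property $T$ for $n=5$ by Kaluba--Nowak--Ozawa \cite{KNO}, for $n\geqslant6$ by Kaluba--Kielak--Nowak \cite{KKN}, and for $n=4$ by Nitsche \cite{Nit}. These proofs verify Ozawa's criterion \cite{Oza} by exhibiting a sum of Hermitian squares in the group ring. Such a certificate is a statement about Hilbert spaces, and it reaches other spaces only through the general results above. It leaves open whether, given $p$, any of the groups $\Aut(F_n)$ has $F_{L^p}$.

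The usual routes to property $F_X$ are analysis along nilpotent or compact subgroups \cite{Laf,Opp,LS}, bounded generation \cite{Mim}, and large spectral gaps of links \cite{DM}. None of them is known to apply to $\Aut(F_n)$, where for instance the subgroups that correspond to rows of matrices are free rather than abelian.

\bigskip

In this paper we answer the question for all uniformly convex spaces.

\begin{thmx}\label{A}
For every modulus of convexity $\delta$ there exists $n_0$ such that, for all $n\geqslant n_0$, every affine isometric action of $\Aut(F_n)$ on a $\delta$-convex Banach space has a fixed point.
\end{thmx}

\begin{thmx}\label{B}
Let $X$ be a superreflexive Banach space and let $C\geqslant1$. There exists $n_0$ such that, for all $n\geqslant n_0$ and every subgroup $\Gamma$ of finite index in $\Aut(F_n)$ or $\Out(F_n)$, every affine action of $\Gamma$ on $X$ whose linear part is bounded by $C$ has a fixed point.
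\end{thmx}

The theorems cover $L^p$-spaces, commutative or not, for every $1<p<\infty$, as well as uniformly bounded representations on Hilbert spaces. Table~\ref{table} compares them with the earlier results known to us. In Section~\ref{sec:fixed} we deduce a version for representations of small exponential growth, Poincar\'e inequalities for product replacement graphs, and a restriction on hyperbolic quotients.

\begin{table}[ht]
\begin{tabular}{@{}lll@{}}\toprule
spaces and actions & rank & reference\\\midrule
Hilbert, isometric & $n\geqslant4$ & \cite{KNO,KKN,Nit}\\
$L^p$ with $1\leqslant p<2+\eps(n)$, isometric & $n\geqslant4$ & the above and \cite{BFGM}\\\midrule
$L^p$ with $2<p<\infty$, isometric & $n\geqslant n_0(p)$ & Theorem~\ref{A}\\
$\delta$-convex, isometric & $n\geqslant n_0(\delta)$ & Theorem~\ref{A}\\
superreflexive, $C$-Lipschitz & $n\geqslant n_0(X,C)$ & Theorem~\ref{B}\\\bottomrule
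\addlinespace[\belowrulesep]
\end{tabular}
\caption{Fixed point theorems for $\Aut(F_n)$.}\label{table}
\end{table}

The argument has two limitations. It uses compactness, and gives no explicit value of $n_0$. It also does not decide whether one rank works for all spaces at once. By \cite{BP}, such a rank could exist only if the corresponding group had no infinite hyperbolic quotient.

Our starting point is the method of Kaluba--Kielak \cite{KK}, which grew out of \cite{KKN}. There the generators are graded by a root system, and the terms of the squared Laplacian are sorted by the subsystem of rank two that a pair of roots spans. Orthogonal pairs commute and contribute non-negatively. Adjacent pairs are controlled by one computation in small rank, which the Weyl group then spreads over the whole system.

We sort pairs of generators in the same way, but we apply the decomposition to the function measuring how far the generators move a point. Positivity for orthogonal pairs is replaced by a fact valid in every Banach space: averaging a point over isometries that commute with $s$ cannot increase the distance by which $s$ moves it. When the rank is large almost all pairs are orthogonal. If fixed points fail to exist, this produces in the limit a cocycle with a strong locality property. We classify these cocycles using only relations between adjacent roots. The computation in small rank is then done by hand, and concerns a single product of four transvections.

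\subsection*{Related work}

Fournier-Facio--Sauer--Schesler \cite{FSS} have recently announced an algebraic criterion for a sequence of groups to have property $T$ eventually, with an application to Brin--Thompson groups. We do not use it, and we claim no novelty for the Hilbertian case of Theorem~\ref{A}.

Two standard devices appear in our proof. The first is to rescale actions without fixed points and pass to a limit. It goes back to Gromov, Mok, Korevaar--Schoen and Shalom; see \cite{Sha,Sta}. The second is to study a representation of an infinite-dimensional group by compressing it to the vectors fixed by the automorphisms of all far-away coordinates. This is the semigroup method of Olshanski, which Neretin \cite{Ner} developed for unitary representations of $\Aut(F_\infty)$. Lemmata~\ref{lem:remove} and~\ref{lem:idem} are elementary Banach space versions of statements from that circle of ideas.

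\section{Roots and displacement}

\subsection{Uniformly convex spaces}

All Banach spaces are real. For an affine action we write $g\cdot x$ for the action on points and $gv$ for its linear part, so that $g\cdot x=gx+b(g)$ where $b(gh)=b(g)+gb(h)$.

\begin{dfn}
A \emph{modulus of convexity} is a function $\delta\colon(0,2)\to(0,1)$. A Banach space is \emph{$\delta$-convex} if and only if
\[
\|u\|,\|v\|\leqslant1\ \text{ and }\ \|u-v\|>\eps\quad\Longrightarrow\quad\tfrac12\|u+v\|\leqslant1-\delta(\eps).
\]
It is \emph{uniformly convex} if and only if it is $\delta$-convex for some $\delta$.
\end{dfn}

An ultraproduct of $\delta$-convex spaces is $\delta$-convex. A uniformly convex space is reflexive. Each of its non-empty closed bounded convex subsets $D$ has a unique shortest vector, and also a unique \emph{centre}, that is, a point $u\in D$ minimising $\sup_{v\in D}\|u-v\|$.

The following form of the ergodic theorem is classical; compare \cite{AB,BFGM}.

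\begin{lem}\label{lem:erg}
Let a group $H$ act by linear isometries on a uniformly convex space $X$. The closed convex hull of every orbit $Hv$ contains exactly one $H$-fixed vector $P_Hv$. The map $P_H$ is linear of norm at most $1$, and has the following properties.
\begin{enumerate}
\item We have $P_Hh=P_H$ for $h\in H$, and $P_HP_{H'}=P_H$ for $H'\leqslant H$. Every linear isometry normalising $H$ commutes with $P_H$.
\item If $\|P_Hv\|=\|v\|$ then $P_Hv=v$.
\item If $H$ is an increasing union of finite groups $H_m$, then the average of $hv$ over $h\in H_m$ converges in norm to $P_Hv$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X'$ be the closed span of all vectors $hv-v$. The closed convex hull of $Hv$ lies in $v+X'$, and its shortest vector is fixed. If $u\neq0$ is fixed, then its norming functionals form a weakly compact convex invariant set. By the Ryll-Nardzewski theorem one of them is invariant, and so vanishes on $X'$. Hence $X=X^H\oplus X'$, and $P_H$ is the projection onto the first summand. This gives (1). Item (2) follows from uniqueness of the shortest vector. Item (3) is clear on $X^H$ and on the vectors $hv-v$, and therefore holds on $X$.
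\end{proof}

\subsection{Transvections and roots}

Let $a_1,a_2,\dots$ be a basis of a free group, and write $[n]=\{1,\dots,n\}$. For a finite set $I\subset\N$, let $G_I$ be the automorphism group of $\langle a_i:i\in I\rangle$, extended by the identity on the other basis elements. Put
\[
G_n=G_{[n]}\cong\Aut(F_n),\qquad G=\bigcup_nG_n,\qquad G^I=\bigcup_{J\cap I=\emptyset}G_J.
\]
The groups $G_I$ and $G^I$ commute. Let $W_n\leqslant G_n$ be the finite group generated by the permutations of the basis and the inversions $\eps_i\colon a_i\mapsto a_i^{-1}$, and let $W=\bigcup_nW_n$.

For a word $w$ not involving $a_i$, let $\rho_{i,w}$ send $a_i$ to $a_iw$ and fix the rest of the basis. The map $w\mapsto\rho_{i,w}$ is a homomorphism, and
\begin{equation}\label{eq:conj}
\varphi\rho_{i,w}\varphi^{-1}=\rho_{i,\varphi(w)}\qquad\text{for }\varphi\in G^{\{i\}}.
\end{equation}
We write $\rho_{ij}=\rho_{i,a_j}$ and $\lambda_{ij}=\eps_i\rho_{ij}\eps_i$, so that $\lambda_{ij}(a_i)=a_j^{-1}a_i$. The elements $\rho_{ij}^{\pm1}$ and $\lambda_{ij}^{\pm1}$ are the \emph{transvections} with \emph{support} $\{i,j\}$. Those lying in $G_n$ form a set $S_n$, which is a single orbit under conjugation by $W_n$. By Nielsen's theorem, $W_n$ and $\rho_{12}$ generate $G_n$.

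As in \cite{KK}, we grade $S_n$ by the root system $\mathtt A_{n-1}$, assigning the root $e_i-e_j$ to $\rho_{ij}^{\pm1}$ and $\lambda_{ij}^{\pm1}$. Two roots are orthogonal exactly when the supports are disjoint, and then the transvections commute. We need the following relations inside a subsystem of type $\mathtt A_2$, where $i,j,k$ are distinct:
\begin{gather}
\rho_{jk}\rho_{ij}\rho_{jk}^{-1}=\rho_{ij}\rho_{ik},\label{eq:A2}\\
\rho_{ij}\text{ commutes with }\rho_{kj}\text{ and with }\lambda_{ik}.\label{eq:comm}
\end{gather}

\subsection{Decomposing the displacement}

Suppose that $G_n$ acts by affine isometries and that $x$ is fixed by $W_n$. All elements of $S_n$ then move $x$ by the same distance, which we denote by $d(x)$. It vanishes if and only if $G_n$ fixes $x$. If $x'$ is an arbitrary point and $\bar x'$ is the average of its $W_n$-orbit, then convexity of the norm gives
\begin{equation}\label{eq:weyl}
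d(\bar x')\leqslant\frac1{|S_n|}\sum_{s\in S_n}\|s\cdot x'-x'\|.
\end{equation}

\begin{dfn}
Let $G$ act by linear isometries on $X$, and let $V_I$ be the space of vectors fixed by $G^I$. A cocycle $b\colon G\to X$ is \emph{local} if and only if it vanishes on $W$ and $b(G_I)\subseteq V_I$ for all finite $I$.
\end{dfn}

Given a finitely supported probability measure $\mu$ on $G_m$, we define an affine map by $A_\mu x=\sum_g\mu(g)\,g\cdot x$. Let $A'_\mu$ be its conjugate by the permutation that swaps $i$ and $i+m$ for all $i\in[m]$. A transvection \emph{links} two disjoint sets if its support meets both of them.

\begin{dfn}
A local cocycle is \emph{extremal} if and only if for all $m$ and $\mu$ as above, some transvection linking $[m]$ and $[2m]\sm[m]$ moves the point $A_\mu A'_\mu0$ by at least $1$.
\end{dfn}

\begin{thm}\label{thm:main}
Let $\delta$ be a modulus of convexity, and suppose that $G$ has no extremal local cocycle with values in a $\delta$-convex space. Then there exists $N\geqslant2$ with the following property. If $n\geqslant N$, if $G_n$ acts by affine isometries on a $\delta$-convex space, and if $x$ is fixed by $W_n$, then there is a $W_n$-fixed point $x'$ with
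\[
\|x'-x\|\leqslant Nn\,d(x)\qquad\text{and}\qquad d(x')\leqslant(1-\tfrac1N)\,d(x).
\]
\end{thm}

\begin{proof}
Suppose that the conclusion fails for every $N$, for a rank $n=n_N\geqslant N$, a space $X_N$ and a point $x_N$. Then $d(x_N)>0$. After translating and rescaling we may assume that $x_N=0$ and $d(0)=1$. Let $b_N$ be the cocycle of the action. By \eqref{eq:weyl},
\begin{equation}\label{eq:min}
\frac1{|S_n|}\sum_{s\in S_n}\|s\cdot x'-x'\|>1-\frac1N\qquad\text{whenever }\|x'\|\leqslant Nn.
\end{equation}
For fixed $g\in G$ the norms $\|b_N(g)\|$ are bounded, since $b_N$ vanishes on $W_n$ and has norm $1$ on transvections. We thus obtain a linear isometric action of $G$ on an ultraproduct $X$ of the spaces $X_N$, and a cocycle $b=(b_N)$. It vanishes on $W$ and has norm $1$ on transvections. We show that it is local and extremal, which is a contradiction.

\smallskip
\emph{Locality.} Fix $g\in G_I$, and apply \eqref{eq:min} to $x'=\frac12b_N(g)$. We split $S_n$ according to whether the support meets $I$. The transvections whose support meets $I$ form a proportion $O(1/n)$ of $S_n$, and each moves $x'$ by at most $1+\|b_N(g)\|$. Any other transvection $s$ commutes with $g$, and so
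\[
s\cdot x'-x'=\tfrac12\big(b_N(s)+gb_N(s)\big).
\]
The norm of this vector is the same for all such $s$, because they are conjugate under $W_n\cap G^I$. Hence in the limit $\frac12\|b(s)+gb(s)\|\geqslant1$, and uniform convexity gives $gb(s)=b(s)$.

The space of $G_I$-fixed vectors is $G^I$-invariant, and $G^I$ is generated by transvections and elements of $W$. So $G_I$ fixes $b(G^I)$ pointwise. Since this holds for every $I$, the cocycle is local.

\smallskip
\emph{Extremality.} Fix $m$ and $\mu$. Let $e_N$ be the largest distance by which a transvection linking $[m]$ and $[2m]\sm[m]$ moves $A_\mu A'_\mu0\in X_N$. Let $c$ bound $\|A_\mu0\|$ for all large $N$.

Cut $[n]$ into $r=\lfloor n/m\rfloor$ consecutive blocks of size $m$ and a remainder. Let $A_1,\dots,A_r$ be the copies of $A_\mu$ on the blocks. These maps are $1$-Lipschitz and commute with each other. The point $x'=A_1\cdots A_r0$ has norm at most $rc$, so \eqref{eq:min} applies to it for large $N$.

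A transvection $s$ commutes with $A_t$ unless its support meets the $t$-th block. If $s$ links the blocks numbered $t$ and $t'$, we therefore have
\[
\|s\cdot x'-x'\|\leqslant\|s\cdot A_tA_{t'}0-A_tA_{t'}0\|\leqslant e_N,
\]
where the last inequality follows by conjugating with a permutation. The remaining transvections form a proportion $O(1/n)$ of $S_n$. Each of them meets at most one block, and so moves $x'$ by at most $1+2c$. Now \eqref{eq:min} gives $\liminf e_N\geqslant1$.
\end{proof}

To prove Theorem~\ref{A} it is thus enough to understand local cocycles.

\section{Local cocycles}

Throughout this section $G$ acts by linear isometries on a uniformly convex space $X$. We put $V=\bigcup_IV_I$. This is a $G$-invariant subspace, since $G_I$ preserves $V_I$ and $V_I\subseteq V_J$ for $I\subseteq J$.

\subsection{Removing indices}

Let $P_I=P_{G^I}$ be the projection onto $V_I$ given by Lemma~\ref{lem:erg}. In particular $P_\emptyset=P_G$. We abbreviate $P_{\{i\}}$ and $V_{\{i\}}$ to $P_i$ and $V_i$. The group $G_I$ commutes with $P_I$, and therefore
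\begin{equation}\label{eq:insert}
P_{J}\,t=P_{J}\,t\,P_I\qquad\text{for }J\subseteq I\text{ and }t\in G_I.
\end{equation}

\begin{lem}\label{lem:remove}
If $v\in V_J$ then $P_Iv=P_{I\cap J}v$, and this vector is the limit, as $m\to\infty$, of the average of $\sigma v$ over $\sigma\in\Sym([m]\sm I)$.
\end{lem}

\begin{proof}
The averages converge to some $u$ by Lemma~\ref{lem:erg}(3). Let $h\in G_{J'}$ with $J'$ disjoint from $I\cap J$. The proportion of permutations $\sigma$ for which $\sigma(J)$ meets $J'$ tends to $0$, and for all the others $h$ fixes $\sigma v\in V_{\sigma(J)}$. So $u$ is fixed by $G^{I\cap J}$, which contains $G^I$. It lies in the closed convex hull of $G^Iv$, and hence equals both $P_Iv$ and $P_{I\cap J}v$.
\end{proof}

\begin{dfn}
For $v\in V_I$, $i\in I$ and $y\notin I$ we set
\[
R_iv=P_I\rho_{iy}v,\qquad L_iv=P_I\lambda_{iy}v,\qquad Q_iv=P_I\rho_{yi}v.
\]
\end{dfn}

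By Lemma~\ref{lem:remove}, the vector $R_iv$ is the Ces\`aro limit of $\rho_{iy}v$ as $y\to\infty$, and similarly for $L_i$ and $Q_i$. Thus the definitions do not depend on $y$ or $I$. They give linear maps $V\to V$ that preserve $V_I$ whenever $i\in I$.

\begin{lem}\label{lem:idem}
Let $v\in V_I$, $i\in I$ and $y\notin I$. Then $R_iv$ is fixed by $\rho_{iy}$, and $Q_iv$ is fixed by $\rho_{yi}$ and $\lambda_{yi}$.
\end{lem}

\begin{proof}
Pick $z\notin I\cup\{y\}$. By \eqref{eq:insert},
\[
R_i^2v=P_I\rho_{iy}\rho_{iz}v\qquad\text{and}\qquad Q_i^2v=P_I\rho_{yi}\rho_{zi}v.
\]
Relations \eqref{eq:A2} and \eqref{eq:comm} give
\[
\rho_{iy}\rho_{iz}=\rho_{yz}\rho_{iy}\rho_{yz}^{-1}\qquad\text{and}\qquad\rho_{yi}\rho_{zi}=\rho_{zy}^{-1}\rho_{yi}\rho_{zy}.
\]
The conjugating elements lie in $G^I$, so they fix $v$ and are absorbed by $P_I$. Hence $R_i^2v=R_iv$ and $Q_i^2v=Q_iv$.

The vector $u=R_iv$ therefore satisfies $P_I\rho_{iy}u=u$. As $\|\rho_{iy}u\|=\|u\|$, Lemma~\ref{lem:erg}(2) shows that $\rho_{iy}u=u$. In the same way $\rho_{yi}$ fixes $Q_iv$. So does $\eps_y$, and hence so does $\lambda_{yi}$.
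\end{proof}

\subsection{The structure of local cocycles}

Let $U$ be the space of vectors in $V_1$ that are fixed by $\eps_1$. For $\xi\in V_1$ we denote by $\xi_k\in V_k$ the image of $\xi$ under any permutation taking $1$ to $k$. When $\xi\in U$, the formula
\[
\partial\xi(g)=(g-1)\sum_{k\in I}\xi_k\qquad\text{for }g\in G_I
\]
does not depend on $I$ and defines a local cocycle.

\begin{ex}
Let $X$ be the $\ell^2$-space of the free group itself, and let $\xi$ be the indicator function of $\{a_1^{\pm1}\}$. Then $\partial\xi(g)$ records how $g$ changes the set of basis elements and their inverses. This cocycle is unbounded, so local cocycles need not be coboundaries.
\end{ex}

\begin{thm}\label{thm:structure}
Every local cocycle is equal to $\partial\xi$ for some $\xi\in U$.
\end{thm}

We prove this in two steps. We will use that $b(wgw^{-1})=wb(g)$ for $w\in W$ whenever $b$ is local.

\begin{lem}\label{lem:in}
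For every local cocycle $b$ there exists $\gamma\in U$ such that $b'=b+\partial\gamma$ satisfies
\begin{equation}\label{eq:in}
\rho_{yj}\,b'(\rho_{ij})=b'(\rho_{ij})\qquad\text{for all distinct }i,j,y.
\end{equation}
\end{lem}

\begin{proof}
Put $c=P_1b(\rho_{21})$. By Lemma~\ref{lem:remove} we have $P_{\{i,j\}}b(\rho_{yj})=c_j$. Since $\rho_{ij}$ and $\rho_{yj}$ commute,
\[
b(\rho_{ij})+\rho_{ij}b(\rho_{yj})=b(\rho_{yj})+\rho_{yj}b(\rho_{ij}).
\]
Applying $P_{\{i,j\}}$ yields
\[
b(\rho_{ij})+(\rho_{ij}-1)c_j=Q_jb(\rho_{ij}),
\]
and this vector is fixed by $\rho_{yj}$ by Lemma~\ref{lem:idem}.

The operator $-\rho_{ij}\eps_j$ preserves the space of $\rho_{yj}$-fixed vectors, and takes the left-hand side to $b(\rho_{ij})+(\rho_{ij}-1)\eps_jc_j$. So for $\gamma=\frac12(c+\eps_1c)\in U$, the vector $b(\rho_{ij})+(\rho_{ij}-1)\gamma_j$ is fixed by $\rho_{yj}$. The same is true of $(\rho_{ij}-1)\gamma_i$, because $\rho_{yj}$ fixes $\gamma_i$ and commutes with $\rho_{ij}$. The sum of these two vectors is $b'(\rho_{ij})$.
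\end{proof}

Let $K$ denote the free group of all automorphisms $\rho_{1,w}$. It is normalised by $G^{\{1\}}$.

\begin{lem}\label{lem:out}
Let $b$ be a local cocycle satisfying \eqref{eq:in}. For all $\varphi\in G^{\{1\}}$ and $u\in K$ we have
\[
u\,b(\varphi)=b(\varphi)\qquad\text{and}\qquad b(\varphi u\varphi^{-1})=\varphi\,b(u).
\]
\end{lem}

\begin{proof}
Let $Y$ be the space of those $v\in V$ such that, for every $j\neq1$, we have $\rho_{yj}v=v$ for all large $y$. An element of $K$ commutes with $\rho_{yj}$ for large $y$, and so $Y$ is $K$-invariant. It contains every $b(\rho_{1k})$: for $j=k$ use \eqref{eq:in}, and for $j\neq k$ use locality. Hence $b(K)\subseteq Y$.

We claim that $R_1v=P_Kv$ for $v\in Y$. Fix $j\neq1$ and a large $y$. The transvection $\rho_{yj}$ fixes $\rho_{1z}v$ for every $z\notin\{1,y\}$, and so it fixes the Ces\`aro limit $R_1v$. By Lemma~\ref{lem:idem}, $\rho_{1y}$ also fixes $R_1v$. Now \eqref{eq:A2} shows that $\rho_{1j}$ fixes $R_1v$. Thus $R_1v$ is a $K$-fixed vector in the closed convex hull of $Kv$, which proves the claim.

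Write $u'=\varphi u\varphi^{-1}$. Evaluating $b$ on both sides of $u'\varphi=\varphi u$ gives
\begin{equation}\label{eq:defect}
b(u')-\varphi b(u)=(1-u')b(\varphi).
\end{equation}
The map $\eta=P_K\circ b$ is a homomorphism from $K$ to the additive group of $X$. Applying $P_K$ to \eqref{eq:defect} shows that $\eta(u')=\varphi\eta(u)$. For $u=\rho_{1j}$ and $\varphi=\rho_{jk}^m$ with $k\notin\{1,j\}$ we obtain
\[
\|\eta(\rho_{1j})+m\,\eta(\rho_{1k})\|=\|\eta(\rho_{1j})\|\qquad\text{for all }m.
\]
Hence $\eta=0$. By the claim, $R_1$ vanishes on $b(K)$.

We now apply $R_1$ to \eqref{eq:defect}. It commutes with $\varphi$, since $\rho_{1y}$ does for large $y$, and so it kills the left-hand side. By locality, $\rho_{1y}$ fixes $b(\varphi)$ for large $y$, so $R_1b(\varphi)=b(\varphi)$. For a large finite set $I$ and $y\notin I$ we conclude that
\[
b(\varphi)=R_1u'b(\varphi)=P_I\,\rho_{1y}u'b(\varphi).
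\]
The vectors $b(\varphi)$ and $\rho_{1y}u'b(\varphi)$ have the same norm, so they are equal by Lemma~\ref{lem:erg}(2). Therefore $u'b(\varphi)=\rho_{1y}^{-1}b(\varphi)=b(\varphi)$. As $u'$ ranges over all of $K$, this is the first assertion. The second then follows from \eqref{eq:defect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By Lemma~\ref{lem:in} we may assume that the cocycle $b$ satisfies \eqref{eq:in}.

Let $w$ be a word not involving $a_1$, and let $y\neq1$ be an index not occurring in $w$. Some element of $G^{\{1\}}$ takes $a_y$ to $wa_y$. By \eqref{eq:conj} and Lemma~\ref{lem:out} we get $\|b(\rho_{1,wa_y})\|=\|b(\rho_{1y})\|$, and hence $\|b(\rho_{1,w})\|\leqslant2\|b(\rho_{12})\|$. So $b$ is bounded on $K$.

The groups $K$ and $\eps_1K\eps_1$ commute, because they multiply $a_1$ on opposite sides. Let $M$ be their product. Then $b$ is bounded on $M$. Moreover $b(\varphi u\varphi^{-1})=\varphi b(u)$ for all $u\in M$, both when $\varphi\in G^{\{1\}}$ and when $\varphi=\eps_1$. The closed convex hull $D$ of $b(M)$ is therefore invariant under the affine action of $M$, and under the linear action of $G^{\{1\}}$ and $\eps_1$. Its centre $\alpha$ is fixed by all of these isometries. This means that $\alpha\in U$ and that
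\begin{equation}\label{eq:centre}
b(u)+(u-1)\alpha=0\qquad\text{for }u\in M.
\end{equation}

Every $u\in M$ lies in $G^{\{y\}}$ for large $y$. The first assertion of Lemma~\ref{lem:out}, with the indices $1$ and $y$ exchanged, shows that $\rho_{y1}$ then fixes $b(u)$. Since $\alpha\in D$, it follows that $\|\rho_{y1}\alpha-\alpha\|\to0$ as $y\to\infty$. This norm does not depend on $y$, because $\alpha\in V_1$. So $\rho_{y1}$ fixes $\alpha$ for all $y\neq1$, and consequently $\rho_{12}$ fixes $\alpha_2$.

Together with \eqref{eq:centre} this gives $(b+\partial\alpha)(\rho_{12})=0$. The cocycle $b+\partial\alpha$ also vanishes on $W$, and hence on all of $G$.
\end{proof}

\subsection{A product of four transvections}

\begin{lem}\label{lem:rank2}
Let $v\in V_1$ satisfy $P_Gv=0$. Then
\[
Q_1R_1v=R_1Q_1v=0\qquad\text{and}\qquad P_2\rho_{21}v=P_2\rho_{12}v=0.
\]
\end{lem}

\begin{proof}
By \eqref{eq:A2} we have $\rho_{12}\rho_{31}=\rho_{31}\rho_{32}\rho_{12}$. The element $\rho_{32}$ commutes with $\rho_{12}$ and fixes $V_1$ pointwise. Hence
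\begin{equation}\label{eq:swap}
\rho_{12}\rho_{31}v'=\rho_{31}\rho_{12}v'\qquad\text{for all }v'\in V_1.
\end{equation}
Applying $P_1$ and using \eqref{eq:insert}, we see that $R_1Q_1v=Q_1R_1v$. Call this vector $u$. It is fixed by $G^{\{1\}}$, and by $\rho_{12}$, $\rho_{21}$ and $\lambda_{21}$ by Lemma~\ref{lem:idem}. The product $\rho_{21}\rho_{12}^{-1}\lambda_{21}^{-1}$ sends $a_1$ to $a_2^{-1}$ and $a_2$ to $a_1$, and together with $W\cap G^{\{1\}}$ it generates $W$. So $u$ is fixed by $G$, and $u=P_Gu=P_Gv=0$.

We also have $Q_1L_1v=0$. Indeed, by Lemma~\ref{lem:idem} the map $Q_1$ agrees on $V_1$ with $P_H$ for $H=\langle\rho_{y1}:y\neq1\rangle$, and $\eps_1$ normalises $H$. Thus $Q_1L_1v=\eps_1Q_1R_1\eps_1v$, which vanishes by the previous paragraph applied to $\eps_1v$.

The transvections $\rho_{31}$ and $\lambda_{13}$ lie in $G^{\{2\}}$, so they are absorbed by $P_2$. By \eqref{eq:comm} and \eqref{eq:insert},
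\[
P_2\rho_{21}v=P_2\rho_{21}\rho_{31}v=P_2\rho_{21}Q_1v.
\]
Lemmata~\ref{lem:idem} and~\ref{lem:remove} turn the last expression into $P_2Q_1v=P_GQ_1v=0$. Similarly, using \eqref{eq:swap} for the third equality,
\[
P_2\rho_{12}v=P_2\rho_{12}\lambda_{13}v=P_2\rho_{12}L_1v=P_2\rho_{12}\rho_{31}L_1v=P_2\rho_{12}Q_1L_1v=0.\qedhere
\]
\end{proof}

The next statement is our computation in small rank.

\begin{lem}\label{lem:four}
Let $g=\rho_{23}\rho_{41}\rho_{12}\rho_{34}$, and let $\xi\in V_1$ satisfy $P_G\xi=0$. Then $P_i\,g\,\xi_k=0$ for all $i,k\in[4]$.
\end{lem}

\begin{proof}
Let $t\in\{\rho_{12},\rho_{34}\}$ have $k$ in its support, and let $t'\in\{\rho_{23},\rho_{41}\}$ have $i$ in its support. The two supports share exactly one index $l$. The other element of the first pair fixes $\xi_k$, and the other element of the second pair is absorbed by $P_i$. By \eqref{eq:insert} and Lemma~\ref{lem:remove},
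\[
P_i\,g\,\xi_k=P_i\,t'\,t\,\xi_k=P_i\,t'\,(P_l\,t\,\xi_k).
\]
If $l\neq k$, then the vector in brackets is zero by Lemma~\ref{lem:rank2}. If $l=k$, then it lies in $V_k$ and is killed by $P_G$. The same lemma now shows that the whole expression vanishes unless $i=k$. Finally let $i=k=l$. Then $k$ is the first index of one of $t,t'$ and the second index of the other. The expression is thus $Q_kR_k\xi_k$ or $R_kQ_k\xi_k$, and both are zero.
\end{proof}

\begin{thm}\label{thm:noext}
No local cocycle with values in a uniformly convex space is extremal.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:structure} the cocycle is $\partial\xi$ for some $\xi\in U$. Subtracting $P_G\xi$ from $\xi$ does not change it, so we may assume that $P_G\xi=0$. With $g$ as in Lemma~\ref{lem:four}, put
\[
h=g(\xi_1+\xi_2+\xi_3+\xi_4)\in V_{[4]}.
\]
Then $P_kh=0$ for every $k\in[4]$.

Let $m=4r$, and let $g_1,\dots,g_r$ be the copies of $g$ on the consecutive quadruples of $[m]$. Let $\mu$ be the law of $\sigma g_1\cdots g_r$, where $\sigma$ is uniform in $\Sym([m])$. The linear part of $A_\mu$ fixes $\xi_k$ for $k>m$, and takes $\xi_1+\dots+\xi_m$ to
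\[
\zeta=\frac r{m!}\sum_{\sigma\in\Sym([m])}\sigma h\in V_{[m]}.
\]
Let $\zeta'$ be the corresponding vector for $A'_\mu$. The point $x_0=-(\xi_1+\dots+\xi_{2m})$ is fixed by the affine action of $G_{2m}$. Therefore $A_\mu A'_\mu0=x_0+\zeta+\zeta'$, and an element $s\in G_{2m}$ moves this point by $\|(s-1)(\zeta+\zeta')\|$.

Let $s$ be a transvection with support $\{i,j\}$, where $i\leqslant m<j\leqslant2m$. It fixes $\sigma h$ unless $i\in\sigma([4])$. For each $k\in[4]$, the permutations with $\sigma(k)=i$ form a left coset of $\Sym([m]\sm\{k\})$. Hence
\[
\|(s-1)\zeta\|\leqslant\frac{2r}m\sum_{k=1}^4\Big\|\frac1{(m-1)!}\sum_{\sigma\in\Sym([m]\sm\{k\})}\sigma h\Big\|.
\]
By Lemma~\ref{lem:remove} the right-hand side tends to $\frac12\sum_k\|P_kh\|=0$ as $r\to\infty$. The same bound holds for $\zeta'$. So for large $r$, every transvection linking $[m]$ and $[2m]\sm[m]$ moves $A_\mu A'_\mu0$ by less than $1$.
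\end{proof}

\section{Fixed points}\label{sec:fixed}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{thm:noext}, the conclusion of Theorem~\ref{thm:main} holds for some $N$. Let $n\geqslant N$. The finite group $W_n$ fixes a point $x$. Applying Theorem~\ref{thm:main} repeatedly, we obtain a Cauchy sequence of $W_n$-fixed points along which $d$ tends to $0$. Its limit $x_\infty$ is fixed by $G_n$, and
\begin{equation}\label{eq:dist}
\|x_\infty-x\|\leqslant N^2n\,d(x).\qedhere
\end{equation}
\end{proof}

We will use two classical facts. By Enflo \cite{Enf}, a superreflexive space has an equivalent uniformly convex norm. By Day \cite{Day}, an $\ell^2$-sum of $\delta$-convex spaces is $\delta'$-convex, with $\delta'$ depending only on $\delta$.

\begin{proof}[Proof of Theorem~\ref{B}]
It is enough to treat subgroups of $\Aut(F_n)$. After changing the norm and enlarging $C$, we may assume that $X$ is $\delta$-convex. As in \cite{BFGM}, put $|v|=\sup_{\gamma\in\Gamma}\|\gamma v\|$. This norm is $\Gamma$-invariant and satisfies $\|v\|\leqslant|v|\leqslant C\|v\|$. If $|u|,|v|\leqslant1$ and $|u-v|>\eps$, then $\|\gamma u-\gamma v\|>\eps/C$ for every $\gamma$, and hence $\frac12|u+v|\leqslant1-\delta(\eps/C)$. So the action is isometric for a norm whose modulus depends only on $\delta$ and $C$.

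Consider the functions $f\colon G_n\to X$ with $f(g\gamma)=\gamma^{-1}\cdot f(g)$ for $\gamma\in\Gamma$. Evaluation on coset representatives identifies them with a finite $\ell^2$-sum of copies of $(X,|\cdot|)$, on which $G_n$ acts by affine isometries through left translation. The modulus of this sum depends only on $\delta$ and $C$. For large $n$, Theorem~\ref{A} provides a fixed function. It is constant, and its value is fixed by $\Gamma$.
\end{proof}

The value of $n_0$ obtained in this proof works equally for the ultrapowers of $X$. This allows us to relax the bound on the linear part.

\begin{cor}
Let $X$, $C$, $n$ and $\Gamma$ be as in Theorem~\ref{B}, and let $\ell$ be the word length for a finite generating set of $\Gamma$. There exists $\eps>0$ such that every affine action of $\Gamma$ on $X$ with $\|\gamma v\|\leqslant Ce^{\eps\ell(\gamma)}\|v\|$ for all $\gamma$ and $v$ has a fixed point.
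\end{cor}

\begin{proof}
Suppose that for every $m$ there is an action without fixed points that satisfies the bound with $\eps=1/m$. Let $D_m(x)$ be the largest distance by which a generator moves $x$. There is a point $x_m$ such that $D_m>\frac12D_m(x_m)$ on the ball of radius $mD_m(x_m)$ around $x_m$, since otherwise we could build a Cauchy sequence converging to a fixed point. Normalise so that $x_m=0$ and $D_m(0)=1$. The limit action on an ultrapower of $X$ has linear part bounded by $C$, and every point is moved by at least $\frac12$ by some generator. This contradicts Theorem~\ref{B} for the ultrapower.
\end{proof}

Lubotzky and Pak \cite{LP} observed that property $T$ for $\Aut(F_n)$ makes product replacement graphs into expanders. These are Schreier graphs for the action of $\Aut(F_n)$ on generating $n$-tuples of finite groups. We obtain the vector-valued statement.

\begin{cor}
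For every uniformly convex space $X$ and all large $n$ there is a constant $c$ such that, for every finite transitive $\Aut(F_n)$-set $\Omega$ and every $f\colon\Omega\to X$,
\[
\frac1{|\Omega|^2}\sum_{\omega,\omega'\in\Omega}\|f(\omega)-f(\omega')\|^2\leqslant\frac c{|\Omega|}\sum_{\omega\in\Omega}\ \sum_{s\in S_n\cup W_n}\|f(s\omega)-f(\omega)\|^2.
\]
\end{cor}

\begin{proof}
The space $L^2(\Omega;X)$, for the uniform probability measure, has a modulus of convexity independent of $\Omega$. Let $D$ be the largest distance by which an element of $S_n\cup W_n$ moves $f$. The $W_n$-average $\bar f$ satisfies $\|\bar f-f\|\leqslant D$ and $d(\bar f)\leqslant D$, the latter by \eqref{eq:weyl}. By \eqref{eq:dist}, $f$ lies within $(1+N^2n)D$ of an invariant function, which is constant. The inequality follows with $c=4(1+N^2n)^2$.
\end{proof}

Bourdon and Pajot \cite{BP} proved that a non-elementary hyperbolic group $\Lambda$ has $H^1(\Lambda,\ell^p\Lambda)\neq0$ whenever $p$ exceeds the Ahlfors regular conformal dimension of $\partial\Lambda$. Since fixed point properties pass to quotients, Theorem~\ref{B} has the following consequence.

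\begin{cor}
For every $p>1$ and all large $n$, if a subgroup of finite index in $\Aut(F_n)$ maps onto a non-elementary hyperbolic group $\Lambda$, then the Ahlfors regular conformal dimension of $\partial\Lambda$ is at least $p$.
\end{cor}

\end{document}
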